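\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathbb D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\id}{\mathrm{id}}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\defin}[1]{\emph{\textbf{#1}}}

\begin{document}
\title{Dynamics and robust non-computability: open sets of systems with non-computable physical measures}
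\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the non-computability of a physical measure can survive all small smooth perturbations. Every closed manifold of dimension at least $11$ carries a nonempty open set of diffeomorphisms, each of which has a physical measure that computes the halting problem. The basin of this measure contains a fixed open set of almost full volume. The same holds on an open set of polynomial maps of a ball. The numbers which occur robustly as time averages are exactly the limits of computable sequences.

The proof constructs a universal computing machine which simulates itself at a smaller scale and cancels its own systematic errors in doing so. This machine is an attracting fixed point of a renormalization operator.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Long term predictions about a dynamical system $f$ are usually statistical. The \emph{basin} of an invariant probability measure $\mu$ is the set of points $x$ for which $\frac1n\sum_{i<n}\delta_{f^i(x)}$ converges to $\mu$. The measure is \emph{physical} if its basin has positive volume. It is \emph{computable} if an algorithm approximates it, in the weak topology, to any requested accuracy.

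Galatolo, Hoyrup and Rojas \cite{GHR} proved that many physical measures are computable, and gave a computable interval map having one which is not. Rojas and Yampolsky \cite{RY20,RY25} found non-computable physical measures in the logistic family, and Rojas and Sablik \cite{RS} found one on a transitive Cantor attractor. These examples are obtained by infinitely many finer and finer adjustments of the map, so one may suspect that the phenomenon cannot be observed. Braverman, Grigo and Rojas \cite{BGR} conjectured that non-computable phenomena in finite dimension are never robust, and proved that random noise makes the ergodic measures computable. Moore \cite{Mo98} had made a similar conjecture about universal computation. In \cite{RY25} it is asked whether non-computable statistics can be generic in a natural setting.

\begin{problem}\label{prob}\
\begin{enumerate}
\item[\textbf{a)}] On a compact phase space, can a non-computable physical measure persist under all small smooth perturbations of the map?
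\item[\textbf{b)}] Which numbers can be time averages, simultaneously for an open set of maps and an open set of initial conditions?
\end{enumerate}
\end{problem}

We answer both questions. A real number is \emph{limit computable} if it is the limit of a computable sequence of rationals, with no information on the speed of convergence.

\medskip
\noindent\textbf{Theorem A.} \textit{Let $M$ be a closed connected manifold of dimension at least $11$ and volume $1$. Let $\alpha\in[0,1]$ be limit computable and let $\varepsilon>0$. There are an integer $r$, a nonempty open set $\mathcal U\subset\mathrm{Diff}^r(M)$, an open set $W\subset M$ of volume greater than $1-\varepsilon$, and disjoint compact sets $K_0,K_1\subset M$ with the following property. Every $f\in\mathcal U$ has an invariant measure $\mu_f$ whose basin contains $W$ and which satisfies}
\[
\mu_f(K_1)=\alpha,\qquad \mu_f(K_0)=1-\alpha .
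\]

The set $\mathcal U$ contains a nonempty open subset of $\mathrm{Diff}^\infty(M)$. The perturbations are not required to preserve a boundary, a symmetry or any other structure. Choosing $\alpha$ to encode the halting problem gives the following.

\medskip
\noindent\textbf{Theorem B.} \textit{Let $n\geq 11$. Every closed $n$-manifold carries a nonempty open set of diffeomorphisms, each having a physical measure which computes the halting problem. The same holds for a nonempty open set in the space of polynomial maps of $\R^n$ of a fixed degree sending the closed unit ball into its interior. For almost every map in this last set, the measure is not computable even with an oracle for the coefficients.}
\medskip

In particular there are examples with rational coefficients. Conversely, a robust time average of a computable observable is limit computable (Remark \ref{converse}), which settles Problem \ref{prob}\,b). The conjecture of \cite{BGR} is thus false if robustness refers to smooth perturbations of the map. There is no conflict with the theorems of \cite{BGR}. Noise makes a new error at each step, while a perturbed map repeats its error whenever it returns to the same place, and we exploit this repetition.

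The closest earlier result is due to Gra\c ca and Zhong \cite{GZ}, who found a sink whose basin is robustly non-computable. Their phase space is unbounded, and different machine configurations are kept a fixed distance apart. This is impossible in a compact space. The universal systems on compact spaces in \cite{Mo91,Tao,CMP} and the non-computable basin probabilities in \cite{Hir} are not shown to survive arbitrary perturbations, and in the logistic family universality is exceptional \cite{RY26}. Open sets of points with prescribed statistical behavior were constructed in \cite{KS,BB} for locally dense, rather than open, sets of maps.

Our main tool is a finite machine $U$ acting on ten real registers (Theorem \ref{attract}). It runs arbitrary programs, one of which simulates $U$ itself at a smaller scale. If the operations of $U$ are slightly wrong, those of the simulated copy are more accurate. Repeating the simulation gives machines whose errors tend to zero exponentially fast, and an orbit descending through them can carry out an infinite computation.

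Reliability through self-simulation is an idea of G\'acs \cite{Gacs}; see also \cite{DRS}. Cancelling a systematic error by repeating it in different frames is the principle of dynamically corrected quantum gates \cite{KV}, and it is used to build accurate inverses in \cite{SCHL,BG}. Two difficulties are specific to our setting. An error in the Jacobian cannot be cancelled by linear changes of frame, and we use M\"obius maps instead. Moreover, there is no external controller: the device which selects the next operation is itself perturbed, and it occupies the same registers as the data.

We do not claim that $\mu_f$ is the only physical measure of $f$. The integer $r$ is very large, and we have not tried to lower the dimension.

\subsection{Plan of the paper}
Section \ref{prelim} introduces the machine $U$. In Section \ref{algebra} we cancel errors to first order, assuming that each operation always makes the same error. In Section \ref{control} we build a controller for which this assumption holds. In Section \ref{self} we run this controller on $U$ and obtain the attracting fixed point. Theorems A and B are proved in Section \ref{stat}.

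\section{Preliminaries on measures and machines}\label{prelim}

\subsection{Computable measures}
We refer to \cite{GHR} for computable metric spaces and measures. Only the following fact is needed.

\begin{lemma}\label{mass}
Let $K_0,K_1$ be disjoint compact sets with $\mu(K_0\cup K_1)=1$. Then $\mu(K_1)$ is computable from $\mu$.
\end{lemma}

\begin{proof}
Cover $K_1$ by finitely many ideal balls whose doubles miss $K_0$. This gives a computable Lipschitz function equal to $1$ on $K_1$ and to $0$ on $K_0$. Its integral is $\mu(K_1)$.
\end{proof}

\subsection{Machines and their response to errors}

\begin{definition}
A \defin{machine} is a finite directed graph in which each edge $e$ carries a compact box $D_e\subset\R^d$ and an analytic diffeomorphism $g_e$ defined near $D_e$, its \defin{gate}. Edges leaving the same vertex have disjoint boxes. If $e:v\to v'$ and $x\in D_e$, the state $(v,x)$ is followed by $(v',g_e(x))$.
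\end{definition}

The \defin{value} $g_\pi$ of a path $\pi$ is the composition of its gates. The values of its prefixes are its \defin{frames}. Write $g^*X=(Dg)^{-1}X\circ g$ for the pullback of a vector field. If each $g_e$ is replaced by $g_e\circ(\id+tX_e)$, then $g_\pi$ becomes $g_\pi\circ(\id+tX_\pi)+O(t^2)$. The \defin{response} $X_\pi$ to the errors $(X_e)$ is determined by
\begin{equation}\label{cocycle}
X_{\pi\pi'}=X_\pi+g_\pi^*X_{\pi'} .
\end{equation}
Errors of the form $X_e=g_e^*B_{v'}-B_v$ are \defin{coboundaries}. They come from changes of coordinates at the vertices.

\subsection{The machine $U$}\label{machine}
Let $d=10$ and $\Lambda=\Z[1/6]$. Let $\D\subset\C$ be the closed disc with diameter $[\frac14,4]$, which is preserved by $x\mapsto1/x$. We fix two constants using the map
\[
H(x,y)=\Big(\frac{25}4x-\frac{20}{3-x}+\frac{20}{3+x}-\frac y4,\ x\Big).
\]
It fixes $p_\pm=\pm(1,1)$, and $DH^4(p_\pm)=\frac1{16}\id$. By Koenigs' argument, the maps $16^n(H^{4n}-p_\pm)$ converge near $p_\pm$ to a local biholomorphism. Choose $r_0>0$ small and $C_0\geq5$ so that these maps, their derivatives and the inverses of their derivatives are bounded by $C_0$ on the complex polydiscs of radius $3r_0$ about $p_\pm$.

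We use three kinds of gates. Their boxes are $[-4,4]^d$, with the restrictions indicated.
\begin{itemize}
\item The \defin{affine gates} are the identity, the transpositions of coordinates, and the maps replacing one coordinate $x_i$ by $-x_i$, $2^{\pm1}x_i$, $3^{\pm1}x_i$, $x_i\pm1$ or $x_i\pm x_k$ with $k\neq i$. They generate the affine group $\mathrm{Aff}_d(\Lambda)$.
\item The \defin{inversion} $J$ replaces $x_d$ by $1/x_d$, for $x_d\in[\frac13,3]$.
\item A \defin{test} is a pair of identity edges leaving one vertex, with $|x_i\mp1|\leq r_0$.
\end{itemize}
Each $D_e$ lies in the interior of a complex polydisc $\Omega_e$. It is given by $|x_k|\leq5$, except that $x_d\in\D$ for an inversion and $|x_i\mp1|\leq2r_0$ for a test.

As in \cite{Mo91}, a coordinate can hold a stack. Fix an integer $\kappa$ with $2^{2-\kappa}<r_0$. A symbol $\pm1$ is pushed by $x\mapsto\pm1+2^{-\kappa}x$, read by a test, and popped by the inverse map. Coordinates $1,2,3$ hold binary strings, coded with a recognizable bottom marker and pushed on top of numbers $y_i\in[-2,2]$. For $i>3$ put $y_i=x_i$. We call $y$ the \defin{content} of the state. Stack operations do not change it.

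The machine $U_0$ is the finite control which repeatedly pops a command from stack $1$ and executes it. The commands are as follows.
\begin{itemize}
\item Apply a given gate to coordinates of index greater than $3$. The outcome of a test is pushed on stack $2$. Such a command takes a bounded number of steps.
\item Exchange the contents $y_i$ and $y_k$, where $i\leq3<k$. To do so, move the string from coordinate $i$ to coordinate $k$ through a third coordinate, then transpose $i$ and $k$.
\item $\mathtt{RUN}(p)$: run a universal Turing machine on the program $p$, with stacks $2$ and $3$ as its tape. Input and output are on stack $2$. The overhead is polynomial in time and linear in space.
\item $\mathtt{LOAD}$ moves the string of stack $2$ to the top of stack $1$, and $\mathtt{DROP}$ erases it.
\item $\mathtt{WAIT}(h)$, with $h$ in unary: count down from $2^h$, in a number of steps comparable to $2^h$.
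\item $\mathtt{FLIP}$: pass through a distinguished identity edge, the \defin{flip}.
\end{itemize}
After each command $U_0$ returns to a vertex $v_0$, which is entered by a single identity edge. By inserting identity edges, we arrange that at most two edges enter any vertex.

The machine $U$ consists of two copies of $U_0$, of \defin{colors} $0$ and $1$, with the flip of each copy redirected to the other copy.

Call a list of commands \emph{idle} if it executes no flip and, when started with stacks $2,3$ empty and a small content, restores these stacks and the content. Let $\cE$ be the set of edges of $U_0$ used by idle lists. Every execution of a command other than $\mathtt{FLIP}$ stays in $\cE$. Indeed, a gate can be prepared by a translation and then undone, a terminating computation can be rerun and its output dropped, and $\mathtt{LOAD}$ copies one bit at a time. By concatenation, we fix one \defin{idle list} which uses all of $\cE$.

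\section{Cancelling systematic errors}\label{algebra}

In this section there is no controller: operations are chosen freely, and each one always makes the same error.

\subsection{Words and loops}
We use three classes $\cP\subset\cM\subset\cF$ of holomorphic vector fields. Write $x'=(x_1,\dots,x_{d-1})$.
\begin{itemize}
\item $\cP$ consists of the polynomial fields of degree at most $2$.
\item $\cF$ consists of the fields whose $i$-th component is a polynomial of degree at most $2$ in $x_i$, for each $i$. Its dependence on the other variables is arbitrary.
\item $\cM$ consists of the fields of $\cF$ which are polynomial of degree at most $2$ in $x'$.
\end{itemize}
M\"obius maps preserve the quadratic fields on the line. Hence $\cF$ is invariant under permutations and under M\"obius maps of any one coordinate, and $\cM$ is invariant under M\"obius maps of $x_d$.

Let $L$ be a large power of $16$. The \defin{letters} are the affine gates, defined on $\C^d$, the inversion, defined for $x_d\in\D$, the flip, and two tests $t_\pm$, equal to the identity on $\{|x_d\mp L|\leq C_0\}$. A \defin{system of errors} assigns a field to each letter in each color. This field lies in $\cM$ for $J$ and $t_\pm$, and in $\cP$ otherwise. Words have values and responses as in \eqref{cocycle}.

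Polydiscs are closed, bounded and centered in $\Lambda^d$. A \defin{loop} on a polydisc $\Delta$ is a word defined on $\Delta$ whose value is the identity and which preserves the color. All fields below depend linearly on the system of errors. The words do not depend on it.

\begin{lemma}\label{neg}
If $w$ is a loop on $\Delta$ with $X_w\in\cF$, there is a loop $w^-$ on $\Delta$ with $X_{w^-}=-X_w$.
\end{lemma}

\begin{proof}
Measure the coordinates from the center of $\Delta$. Let $R_i$ be the map $x_i\mapsto-x_i$, and let $\gamma_i$ be the map $x_i\mapsto a/(1+bx_i)$. Take for $a$ and $b$ powers of $2$ so small that $\gamma_i(\Delta)\subset\Delta$ and $1+bx_i\in\D$ on $\Delta$.

The operator $1+R_i^*$ reduces the $i$-th component of a field in $\cF$ to $cx_i\partial_i$, where $c$ does not depend on $x_i$. Since $\gamma_i^*(x_i\partial_i)=-(x_i+1/b)\partial_i$, the operator
\[
Z_i=(1+R_i^*)(1+\gamma_i^*)(1+R_i^*)
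\]
annihilates the $i$-th component. The $Z_i$ preserve $\cF$ and act on each component separately, so their product vanishes on $\cF$. Expanding it gives
\[
1+\sum_{j=1}^{8^d-1}\Gamma_j^*=0\quad\text{on }\cF,
\]
where each $\Gamma_j$ sends $\Delta$ into itself. Choose words $p_j,q_j$ with values $\Gamma_j,\Gamma_j^{-1}$, made of transpositions and gates involving one coordinate. Put $\cN(w)=\prod_jp_jwq_j$. Then
\[
X_{\cN(w)}=-X_w+X_{\cN(\emptyset)},\qquad X_{\cN(\emptyset)}\in\cF .
\]
The last term is the error made by the conjugating words. We remove it by feeding it back: take $w^-=\cN(w\,\cN(\emptyset))$.
\end{proof}

If $a$ is a letter other than a test and $\bar a$ is the inverse letter, then $a\,\bar a\,(a\bar a)^-$ has response zero. Proceeding letter by letter, every word $w$ without tests has an \emph{exact inverse} $w^{-1}$, meaning that $ww^{-1}$ is a loop with response zero.

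Call a field \defin{realizable} on $\Delta$ if it is the response of a loop on $\Delta$. Prefixing that loop to a word adds the field to its response. Realizable fields are closed under sums, and under negation within $\cF$. They are closed under pullback by the value of a word $w$ without tests, by conjugating with $w$ and $w^{-1}$. Finally, if two words $w,w'$ without tests have the same value and the same effect on the color, then $X_w-X_{w'}$ is realized by $w(w')^{-1}$.

\subsection{Measuring and injecting errors}
Fix the initial color. A linear form $\ell$ in the errors is \defin{available} if $\ell\,\partial_1$ is realizable on every polydisc. Pulling back by scalings shows that the available forms make a $\Lambda$-module.

\begin{lemma}\label{coef}
A field in $\cP$ with available coefficients is realizable on every polydisc. Conversely, a field in $\cP$ which is realizable on some polydisc has available coefficients.

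The same holds with $x_d\in\D$ as a parameter: the fields lie in $\cM$ and have last component zero, the coefficients are functions of $x_d$, and the polydiscs are of the form $\Delta'\times\D$.
\end{lemma}

\begin{proof}
Let $\ell$ be available, and let $u$ be $x_1$ plus an affine function over $\Lambda$ of the other variables. Pull $\ell\partial_1$ back by $x_1\mapsto1/(1+bu)$, where $b=\pm2^{-k}$ is small enough for the given polydisc. The result is $-b^{-1}(1+bu)^2\ell\partial_1$. Since $(1+bu)^2+(1-bu)^2-2=2b^2u^2$, the field $u^2\ell\partial_1$ is realizable. The squares $u^2$ span the polynomials of degree at most $2$ over $\Lambda$, and transpositions give the other components.

For the converse, pull back by an affine contraction to make the polydisc as large as needed. This changes the coefficients by an invertible $\Lambda$-linear map. Let $\tau_i$ be the unit translation of $x_i$ and $R_i$ its change of sign. The operators $(1-R_l^*)(\tau_i^*-1)(\tau_k^*-1)$ isolate the quadratic coefficients, up to factors $2$ or $4$. So these coefficients are available, and we can subtract the quadratic part. Treat the linear part and then the constant part in the same way.

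With a parameter, use the same maps on the variables $x'$ only.
\end{proof}

\subsection{Corrected gates}

\begin{proposition}\label{gates}
There are fields $B_0,B_1\in\cP$, depending linearly on the errors of the affine letters, with the following property. For each letter, with gate $g$, and each polydisc in its domain, there is a word with the same value and effect on the color whose response is $g^*B_{c'}-B_c$. Here $c,c'$ are the initial and final colors, and the word does not depend on $c$.
\end{proposition}

\begin{proof}
\emph{Affine gates.} Fix the color. Let $Q$ be the $\Lambda$-module generated by the coefficients of the errors of the affine letters, divided by its available elements. By Lemma \ref{coef}, the response of a word in the affine letters, read as a polynomial field with coefficients in $Q$, depends only on its value $g$. Call it $\chi(g)$. Then $\chi(g'\circ g)=\chi(g)+g^*\chi(g')$. We show that $\chi$ is a coboundary.

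Let $S(x)=2x$. The operator $S^*$ multiplies terms of degree $k$ by $2^{k-1}$, so after subtracting a coboundary $\chi(S)$ is linear. For the translation $\tau_v$, the relation $S\circ\tau_v=\tau_v^2\circ S$ gives
\[
\chi(\tau_v)+(\tau_v^*-1)\chi(S)=S^*(1+\tau_v^*)\chi(\tau_v).
\]
The second term on the left is constant. If $\chi(\tau_v)$ had degree $k\in\{1,2\}$, its leading part would be annihilated by $2^k-1$, which is a unit of $\Lambda$. Hence $\chi(\tau_v)$ is constant. It is additive in $v\in\Lambda^d$, and therefore $\Lambda$-linear. Subtracting the coboundary of a linear field makes it zero and does not change $\chi(S)$.

For linear $g$, the relation $g\circ\tau_v=\tau_{gv}\circ g$ now shows that $\chi(g)$ is translation invariant, hence constant. Thus $\chi(S)=0$. Since $g$ commutes with $S$, we get $S^*\chi(g)=\chi(g)$, and so $\chi(g)=0$.

Lifting from $Q$, we obtain $B_c$ such that the error of each affine letter differs from $g^*B_c-B_c$ by a field with available coefficients. This difference is removed by prefixing a loop.

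From now on we subtract $g^*B_{c'}-B_c$ from the error of every letter. This preserves the classes of the errors and the responses of loops. Every affine map over $\Lambda$ has a word with response zero, and we need such words for the other letters.

\emph{The inversion.} Let $X\in\cM$ be its error. Affine maps $g$ of the variables $x'$ commute with $J$, so $g^*X-X$ is realizable. Let $S_k$ multiply $x'$ by $k$. We can therefore replace $X$ by $3X-3S_2^*X+S_3^*X$, whose last component does not depend on $x'$.

For $i<d$, the fields $(\tau_i^*-1)X$ and $(R_i^*-1)X$ are now realizable and have last component zero. Their coefficients determine those of the first $d-1$ components of $X$ by $\Lambda$-linear formulas. We remove these components using Lemma \ref{coef} with a parameter. What remains is $(a_0+a_1x+a_2x^2)\partial_d$, where $x=x_d$.

Near $x=1$ we have the two identities
\[
J(2x)=\tfrac12J(x),\qquad J(1+x)=1-J(1+J(x)).
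\]
The responses of the two sides of the first differ by $-a_0/2+a_2x^2$. So $a_0$ and $a_2$ are available, and we remove them. The responses of the two sides of the second then differ by $a_1(1+x+x^2)$, and we remove $a_1$.

\emph{The flip.} It commutes with all affine maps, so its error $X$ has $(\tau_i^*-1)X$ and $(R_i^*-1)X$ realizable for all $i$. As above, the coefficients of $X$ are available.

\emph{The tests.} Use $t_\pm(t_\pm)^-$.

All these constructions are symmetric in the two colors.
\end{proof}

We now attach to each edge $e$ of $U_0$ a nonempty word $W(e)$, defined on $\Omega_e$, with value $g_e$ and response $g_e^*B_{c'}-B_c$. Proposition \ref{gates} does this unless $e$ belongs to a test.

For a test, move the tested coordinate to position $d$, and replace $x_{d-1}$ by $x_d+2^{-k}x_{d-1}$, where $5\cdot2^{-k}\leq r_0$. Apply $LH^{4n}$ to $(x_d,x_{d-1})$, where $L=16^n$. The image lies in the polydisc of radius $C_0$ about $(0,\dots,0,\pm L,\pm L)$. Apply $t_\pm(t_\pm)^-$ there, and undo the preparation. The map $H$ is a composition of affine maps over $\Lambda$ and of inversions near $1$ and $2$, so all of this can be written with corrected words. The two words of a test agree up to their first test letter. By the choice of $C_0$ and the proof of Lemma \ref{neg}:
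\begin{itemize}
\item[(T)] the number of test letters in $W(e)$, the derivatives of the frames at which they occur, and the inverses of these derivatives are bounded independently of $L$.
\end{itemize}

\section{Making the errors systematic}\label{control}

A controller which reads a word must remember its position in the word, and its errors depend on that position. We show that this dependence can be made a coboundary.

\subsection{Register programs}

\begin{definition}
A \defin{register program} is a finite graph acting on a data vector $\xi\in\C^d$, a color, and integer registers $z\in\Z^d$ with $z_9=z_{10}=0$. Each vertex carries one instruction:
\begin{itemize}
\item \emph{shift} a register by $\pm1$;
\item \emph{read} a register, with one outgoing edge for each value in a finite range;
\item apply a letter to $\xi$, which is allowed only if $z_i=0$ for the coordinates $i$ it involves. A test has two outgoing edges, $t_+$ and $t_-$.
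\end{itemize}
In each color, each edge $p$ has an error $Y_p(z)$. This is a vector field in $\xi$ which depends \emph{affinely} on $z$. It lies in $\cM$ for inversions and tests, and in $\cP$ otherwise.
\end{definition}

The errors of different edges are unrelated. As long as $\xi$ does not move, the contribution of an edge to the response depends only on the number of passages through it and on the sum of $z$ over these passages. A program \emph{forgets} information by merging branches. We call $(z_1,\dots,z_5)$ the \defin{address}.

\begin{lemma}\label{lookup}
Let $\varphi$ be a function on a finite set of addresses. There is a routine which starts and ends with $z_6=z_7=z_8=0$, restores the address $\lambda$, and exits at a vertex determined by $\varphi(\lambda)$. Its response is an affine function of $\lambda$ whose coefficients depend only on $\varphi(\lambda)$ and on the errors.
\end{lemma}

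\begin{proof}
We scan the whole table twice, with opposite counters. By a constant shift, undone at the end, assume that the addresses $\lambda_1,\dots,\lambda_n$ have positive entries. Order them and their negatives cyclically by $\lambda_i\to-\lambda_{i+1}\to\lambda_{i+1}$, with indices modulo $n$. Put $\varphi=*$ on the negatives. Write $(j,s,f)=(z_6,z_7,z_8)$ and set it to $(1,1,0)$.
\begin{enumerate}
\item Read the address, replace it by its successor, and forget it.
\item Read $j$. If $j=\pm n$, add $\pm1$ to $f$. Forget $j$.
\item Read the address and forget everything except its value under $\varphi$.
\item Read $f$ and reset it to $0$. If the remembered value is $*$, go to (1). Otherwise:
\begin{itemize}
\item if $f$ was $0$, forget the value, read $s$, add $s$ to $j$, and go to (1);
\item if $f$ was $1$, set $(j,s)=(-1,-1)$ and go to (1);
\item if $f$ was $-1$, set $j=s=0$ and exit with the remembered value.
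\end{itemize}
\end{enumerate}
The address makes two full turns, during which $(j,s,f)$ takes opposite values. Steps (2)--(4) see $|j|=n$ exactly at the addresses $\pm\lambda$. So the exit is correct.

In steps (1) and (3), each address is treated twice, with opposite $(j,s,f)$. In step (2), each value of $j$ is treated twice, with opposite addresses. These steps therefore contribute a field independent of $\lambda$.

In step (4), the edges with $f\neq0$ are used only at the addresses $\pm\lambda$. The edge with $f=0$ and a given remembered value is used twice, with opposite $(j,s)$, at every address having that value other than $\pm\lambda$. The edges which read $s$ and shift $j$ are used, for each $s$, once at every positive address other than $\lambda$, while $j$ runs through $s,2s,\dots,(n-1)s$. Given $\varphi(\lambda)$, all these contributions are affine in $\lambda$. So are those of the initial and final shifts.
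\end{proof}

\subsection{Balanced polygons}
The address will move along polygons chosen so that all journeys make the same error, up to a coboundary. Let $\mathbf e_1,\dots,\mathbf e_5$ be the standard basis of $\R^5$.

\begin{lemma}\label{poly}
Consider a finite directed graph whose vertices are distinct points of $\Q^5$, with at most two arrows entering and two leaving each vertex. The arrows can be drawn as simple polygons, with rational corners and sides parallel to the axes, which meet each other and the vertices only at their endpoints. Distinct initial directions may be prescribed at each vertex. Moreover, for some $n$, every polygon satisfies
\begin{equation}\label{balance}
\int|dz_i|=n,\qquad\int z_k\,|dz_i|=0,\qquad\int(z_k\,dz_i-z_i\,dz_k)=0\qquad\text{for all }i,k.
\end{equation}
\end{lemma}

\begin{proof}
Draw disjoint polygons in general position, each having a corner in every open orthant. For each pair $i<k$, let each polygon have a side parallel to $\mathbf e_i$, and consider the plane through this side parallel to $\mathbf e_k$. Each such plane fixes three of the five coordinates. By general position we may assume that these planes are disjoint, and that each meets the polygons only in its own side.

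Replace the middle third of that side by the three other sides of a rectangle in its plane. Among the integrals of the third kind, this changes only the one indexed by $i,k$. A suitable rational height makes it zero.

Now fix $i$ and a polygon. Choose rational points $c_j$, one in each open orthant, inside sides not parallel to $\mathbf e_i$. The origin is interior to their convex hull. So for every large integer $n$ there are rationals $l_j\geq0$ with
\[
\sum l_j=n-\int|dz_i|,\qquad\sum l_jc_j=-\int z\,|dz_i| .
\]
Near $c_j$, replace the side by a square wave in the direction $\mathbf e_i$ which is symmetric about $c_j$ and whose sides parallel to $\mathbf e_i$ have total length $l_j$. With many oscillations, it fits in an arbitrarily small ball. It adds $l_j$ to $\int|dz_i|$ and $l_jc_j$ to $\int z\,|dz_i|$, and by symmetry it changes no other integral in \eqref{balance}. Do this for all $i$ and all polygons, with a common $n$.
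\end{proof}

\subsection{The controller}

\begin{proposition}\label{program}
There are a register program $P$, a starting vertex, and register values $z_v$ indexed by the vertices of $U_0$, with the following property. Let $e:v\to v'$ be an edge of $U$ and let $\xi\in\Omega_e$. Started at $(z_v,\xi)$, the program follows a path independent of $\xi$ and of the color, and returns to its starting vertex at $(z_{v'},g_e(\xi))$, in the color of $v'$. The response of this path is
\[
g_e^*B_{v'}-B_v .
\]
The fields $B_v\in\cP$ depend linearly on the errors of the edges other than inversions and tests. Property \textup{(T)} holds for this path.
\end{proposition}

\begin{proof}
Choose a point of $\Q^5$, called a \emph{station}, for each vertex of $U_0$ and for each intermediate position in the words $W(e)$. The two words of a test share the stations of their common prefix. Each occurrence of a letter $a$ thus leads from a station $b$ to a station $b'$. Choose for it five \emph{sites}
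\[
p_1=3u,\quad p_2=7u,\quad p_3=5u,\quad p_4=-7u,\quad p_5=-8u .
\]
Here $u\in\Q^5$ vanishes on the coordinates involved in $a$ and is otherwise generic, so that all sites and stations are distinct. The multipliers satisfy the Prouhet type identities
\begin{equation}\label{prouhet}
3+5-8=0,\qquad7-7=0,\qquad3^2+5^2+8^2=7^2+7^2 .
\end{equation}
Join $b\to p_1\to\dots\to p_5\to b'$ by polygons as in Lemma \ref{poly}, leaving each site in the direction $\mathbf e_1$. For the letter $t_-$, leave $p_1,p_3,p_5$ in the direction $-\mathbf e_1$ instead. The first test letters of the two words of a test share their sites, and have one polygon for each outcome leaving $p_1,p_3,p_5$. Multiply everything by a common denominator, so that the polygons become lattice paths. Let $z_v$ be the station of $v$, completed by zeros.

The program repeatedly looks up its address by Lemma \ref{lookup} and performs the action it finds. Away from the sites, the action is the next unit step of the polygon. At $p_1,p_3,p_5$ it is the letter $a$, and at $p_2,p_4$ it is the inverse letter $\bar a$, in each case followed by the first step of the next polygon. For a test, $\bar a$ is the identity, and the outcome selects the step $\pm\mathbf e_1$. The table records only the action. So the response of a lookup together with its action is affine in the address, with coefficients depending only on the action (and on its outcome, for a test).

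Write the response for the step $\pm\mathbf e_i$ as $F_i(z)\pm G_i(z)$, where $z$ is the midpoint of the step and $F_i,G_i$ are affine. The sum along a polygon from $p$ to $p'$ is $\sum_i\int F_i\,|dz_i|+\sum_i\int G_i\,dz_i$. By \eqref{balance}, it equals
\[
A+\Phi(p')-\Phi(p).
\]
Here $A\in\cP$ is the same for all polygons, and $\Phi$ is a polynomial of degree at most $2$ with values in $\cP$ and $\Phi(0)=0$. Both depend on the color.

At a site, the first step is replaced by another action. The resulting correction is affine in the site, and by \eqref{prouhet} its sums over $p_1,p_3,p_5$ and over $p_2,p_4$ do not depend on $u$. The six polygons are traveled alternately in the frames $\id$ and $g_a$. Again by \eqref{prouhet},
\[
\Phi(p_1)+\Phi(p_3)+\Phi(p_5)=\Phi(p_2)+\Phi(p_4).
\]
Hence the response from $b$ to $b'$ is
\[
X_a+g_a^*\Phi_{c'}(b')-\Phi_c(b),
\]
where $X_a$ depends only on the letter and on the color. The fields $X_a$ form a system of errors in the sense of Section \ref{algebra}.

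Along $W(e)$ the terms in $\Phi$ telescope. The result follows with $B_v=B_c+\Phi_c(z_v)$, where $c$ is the color of $v$. Each test letter is executed three times in the same frame, so (T) is preserved.
\end{proof}

\section{A machine which simulates itself}\label{self}

\subsection{Running the controller on $U$}
Let $\delta$ be a small power of $2$, and let $\eta=2^{-m}$. We choose $L$, which determines $P$, then $\delta$, then $m$. In this subsection and the next, $C$ denotes constants independent of all these choices. The symbols $O$ and $o$ refer to $m\to\infty$ with $P$ and $\delta$ fixed. Only bounded sets of $z$ and $\xi$ occur.

We store the registers and the data of $P$ together in the content of $U$:
\[
y=\eta^3z+\eta^5\xi .
\]
A coordinate is \emph{at scale $a$} when it has been doubled or halved so that $\xi_i$ appears with the factor $a$. Put $h(u)=1-J(1+u)=u/(1+u)$. Its $n$-th iterate is $u/(1+nu)$.

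To execute an instruction of $P$, the machine first runs the idle list. It then uses exchanges to bring the coordinates involved out from under the stacks, performs the following operations, and undoes the exchanges. Below, $k\in\{9,10\}$ is an auxiliary coordinate different from $i$.
\begin{enumerate}
\item \emph{Linear gates and the flip} are applied directly.
\item \emph{Shift of $z_i$.} Bring $x_k$ to scale $\eta^2$, add $\pm1$, and return it to scale $\eta^5$. It has been displaced by $\pm\eta^3$. Add $x_k$ to $x_i$, undo the displacement, and subtract $x_k$ from $x_i$.
\item \emph{Translation of $\xi_i$.} Do the same with $x_i$ at scale $\eta^2$, making the addition and the subtraction with $x_k$ at scale $\eta^4$. Then restore the scales.
\item \emph{Reading $z_i$.} Using shifts, it suffices to decide whether a register with values in $[0,2^l]$ is zero. Scale the coordinate to $2^{-l}z_i+O(\eta^2)$ and apply $2nh^n-1$, where $n$ is a large fixed power of $2$. The result is near $-1$ if $z_i=0$, and near $1$ otherwise. Test it and undo these operations.
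\item \emph{Inversion.} Translate $\xi_d$ by $-1$, bring it to scale $\delta$, apply $h$ exactly $1/\delta$ times, and restore the scale. This replaces $\xi_d-1$ by $h(\xi_d-1)$. A change of sign and a translation give $1/\xi_d$.
\item \emph{Test.} Bring $x_d$ to scale $1/L$, test it, and restore the scale.
\end{enumerate}

These commands are issued, through $\mathtt{RUN}$ and $\mathtt{LOAD}$, by a Turing machine program. It holds the description of $P$, the current vertex, and $m$ and a counter in binary. It outputs the next commands followed by a call to itself, which is possible by the recursion theorem. Between instructions, the strings on the stacks depend only on the vertex of $P$. Thus each edge of $P$ corresponds to one path of $U$, whatever the values of $z$ and $\xi$. This path has $O(m^2)$ steps and its stacks have length $O(\log m)$.

In (5) and (6), only $O(\log m)$ commands are executed while $x_d$ is at a scale $a\geq m^{-2}$. We load all of them in advance, so that each costs at most $C$ steps.

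\begin{lemma}\label{taylor}
Let $X=(X_e)$ be errors of $U$, holomorphic and bounded by $1$ on the polydiscs $\Omega_e$. In the coordinate $\xi$, the response of the path executing an edge $p$ of $P$ is $Y_p(z)$ plus a remainder. Here $Y_p$ is an error of the kind allowed in a register program, and it is linear in $X$. The remainder is at most
\[
o(1)\ \text{ in cases (1)--(4)},\qquad C\delta+o(1)\ \text{ in case (5)},\qquad CL^{-2}+o(1)\ \text{ in case (6)}.
\]
In cases (1)--(4), $Y_p$ depends only on the $2$-jets of $X$ at finitely many points of the boxes $D_e$.
\end{lemma}

\begin{proof}
In cases (1)--(4), the position before any step has the form $\Theta(Az+A'\xi)$, where $A,A'$ are linear and
\[
\norm A=O(\eta^3),\qquad\norm{A'}=O(\eta^2),\qquad\norm{A'^{-1}}=O(\eta^{-5}).
\]
The value of a register being read is determined by $p$, and is included in $\Theta$. The map $\Theta$ is composed of translations, a map from a finite list independent of $m$, and the pushes of $O(\log m)$ symbols. So $\Theta^*X_e$ is holomorphic and bounded by $m^{O(1)}$ on a fixed neighborhood of $0$.

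In its Taylor series, keep the terms which have total degree at most $2$ and degree at most $1$ in $z$. After returning to the coordinate $\xi$, the others contribute
\[
m^{O(1)}\,\eta^{-5}\big((\eta^3)^2+(\eta^2)^3\big)=m^{O(1)}\eta .
\]
The sum over all steps is $o(1)$.

In cases (5) and (6), the idle list, the translations and the change of sign are treated as above, and pulled back by a M\"obius map of $\xi_d$. At any other step the position is
\[
\big(\Theta'(y'),\ \Theta''(u)\big),\qquad u=a\,\mu(\xi_d).
\]
Here $y'=O(\eta^3)$ consists of the first $d-1$ contents, $\Theta'$ consists of pushes, and $a\geq\eta^5$ is the current scale. The map $\Theta''$ lies in a fixed compact family of M\"obius maps. In case (5), $\mu(\xi_d)=(\xi_d-1)/(1+t(\xi_d-1))$ with $0\leq t\leq1$. In case (6), $\mu(\xi_d)=\xi_d\mp L$. In both cases $|\mu|$ and $|\mu'|^{\pm1}$ are at most $C$.

Express the error in the variables $(y',u)$. It is bounded by $m^{O(1)}$, and its last component is bounded by $C$. Expand it to first order in $y'$, which again costs $m^{O(1)}\eta$. Then expand its last component, and only that one, to second order in $u$. This costs $Ca^3/a=Ca^2$. The part that we keep is affine in $z$, and it lies in $\cM$ because $\mu$ is a M\"obius map.

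It remains to sum $Ca^2$ over the steps. Those with $a<m^{-2}$ contribute $O(m^{-2})$. Among the others there are at most $C$ steps at each dyadic scale, together with at most $C/\delta$ steps at scale $\delta$ in case (5). This gives $C\delta$ and $CL^{-2}$ respectively.
\end{proof}

\subsection{The first order estimate}
For a vertex $v$ of $U$, consider the state at $v_0$, in the color of $v$, whose stacks correspond to the starting vertex of $P$ and whose content is $\eta^3z_v+\eta^5\xi$. Denote its position by $\iota_v(\xi)$. For an edge $e:v\to v'$, let $\theta(e)$ be the path of $U$ which executes the path of Proposition \ref{program}. Then
\begin{equation}\label{exact}
g_{\theta(e)}\circ\iota_v=\iota_{v'}\circ g_e .
\end{equation}
The substitution $\theta$ commutes with the exchange of colors.

By Proposition \ref{program}, the fields $Y_p$ of Lemma \ref{taylor} add up to a coboundary. The remainders are pulled back by finitely many frames depending only on $P$, and those of the tests are controlled by (T). Hence, in the supremum norms on the polydiscs $\Omega_e$,
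\begin{equation}\label{first}
\norm{\iota_v^*X_{\theta(e)}-(g_e^*B_{v'}-B_v)}\leq\big(CL^{-2}+C_P\,\delta+o(1)\big)\norm X ,
\end{equation}
where $C_P$ depends only on $P$. The fields $B_v\in\cP$ depend linearly on finitely many $2$-jets of $X$.

Likewise, if $\Psi$ is a frame of $\theta(e)$, the derivative of $\Psi\circ\iota_v$ is at most $C/L+C_P\delta+o(1)$. We may therefore assume that
\begin{equation}\label{contract}
\Psi\circ\iota_v\text{ sends $D_e$ into the interior of the next box, with derivative at most }\tfrac14 .
\end{equation}

\subsection{An attracting fixed point}
To obtain diffeomorphisms later, we add a variable $\omega\in[-1,1]^q$, with $q\geq1$. A \defin{perturbation} is a family $E=(E_e)$ of $C^r$ maps $E_e=(E_e^x,E_e^\omega)$ on the boxes $D_e\times[-1,1]^q$. The perturbed machine $U_E$ has the gates
\[
G^E_e(x,\omega)=(g_e(x),0)+E_e(x,\omega).
\]
Let $B_v$ be the fields in \eqref{first} for $X_e=(Dg_e)^{-1}E_e^x(\cdot,0)$. Let $e_0$ be the edge entering $v_0$ in the color of $v$, and let $\beta_v$ be the Taylor polynomial of order $2$ at $x=0$ of $E^\omega_{e_0}(\iota_v(x),0)$. Put
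\[
I^E_v(x,\omega)=\big(\iota_v(x+B_v(x)),\ \eta^{10}\omega+\beta_v(x)\big).
\]
For small $E$, the \defin{renormalization} $\cR E$ is the perturbation defined by
\[
G^{\cR E}_e=(I^E_{v'})^{-1}\circ G^E_{\theta(e)}\circ I^E_v .
\]
It is well defined by \eqref{contract}, and $\cR0=0$ by \eqref{exact}. An orbit of $U_{\cR E}$ along a path $\pi$ gives an orbit of $U_E$ along $\theta(\pi)$.

\begin{theorem}\label{attract}
For suitable $L,\delta$ and every large $m$, there are $r$, $C$ and $\rho<1$ such that
\[
\norm{\cR^kE}_{C^r}\leq C\rho^k\norm E_{C^r}\qquad(k\geq0)
\]
whenever $\norm E_{C^r}$ is small enough.
\end{theorem}

\begin{proof}
Let $TE=\frac d{dt}\cR(tE)|_{t=0}$.

\emph{Holomorphic perturbations.} Suppose that $E$ is holomorphic and bounded by $1$ on the sets $\Omega_e\times\{|\omega|\leq2\}$. The $x$-component of $TE$ is $Dg_e$ applied to the field estimated in \eqref{first}, plus one further term. That term comes from the first step of $\theta(e)$, the only one at which the unperturbed value of the extra variable is not zero. Its size is $m^{O(1)}\eta^{10}\eta^{-5}$. The $\omega$-component of $TE$ is
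\[
\eta^{-10}\big(E^\omega_{e_0}(\iota_{v'}(g_ex),0)-\beta_{v'}(g_ex)\big)=O(\eta^{-10}\eta^{15}).
\]
Choosing $L$, $\delta$ and $m$ in this order, we make the norm of $T$ at most $\frac12$ on these perturbations. By Cauchy's estimates, $T^kE\to0$ in every $C^r$ norm when $E$ is polynomial. The parameters are now fixed.

\emph{Smooth perturbations.} Write $\norm\cdot_r$ for the $C^r$ norm, with $r\geq4$. Apply the chain rule to the finite composition which defines $\cR E$. In the derivative of order $r$, each term containing $D^rE$ is evaluated on $r$ copies of the derivative of an initial part of the composition. For small $E$, that derivative is at most $\frac12$ by \eqref{contract}. These terms therefore add up to at most $C'2^{-r}\norm E_r$, where $C'$ does not depend on $r$. The other terms, and the derivatives of lower order, differ from their values at $E=0$ by $O(\norm E_{r-1})$. Here we use that $B_v$ and $\beta_v$ are polynomials depending only on $2$-jets. So, for large $r$,
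\begin{equation}\label{LY}
\norm{\cR E}_r\leq\tfrac12\norm E_r+C\norm E_{r-1},\qquad\norm{TE}_r\leq\tfrac12\norm E_r+C\norm E_{r-1}.
\end{equation}
The operator $T$ is also bounded on $C^{r-1}$, and Taylor's formula gives
\begin{equation}\label{second}
\norm{\cR E-TE}_{r-1}\leq C\norm E_r^2 .
\end{equation}

The inclusion of $C^r$ in $C^{r-1}$ is compact. By Hennion's theorem \cite{Hen}, the second inequality of \eqref{LY} then implies that the essential spectral radius of $T$ on $C^r$ is at most $\frac12$. So the spectral projection for the part of the spectrum in $\{|\zeta|\geq1\}$ has finite rank. It vanishes on every $E$ with $T^kE\to0$, hence on polynomials, hence everywhere by density. Thus $T$ has spectral radius less than $1$ on $C^r$.

By \eqref{second} and induction, $\norm{\cR^kE-T^kE}_{r-1}\leq C_k\norm E_r^2$. Iterating the first inequality of \eqref{LY} gives
\[
\norm{\cR^nE}_r\leq\Big(2^{-n}+C\sum_{k<n}2^{k+1-n}\norm{T^k}\Big)\norm E_r+C'_n\norm E_r^2 .
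\]
The bracket tends to $0$. For one large $n$ and all small $E$ we thus have $\norm{\cR^nE}_r\leq\frac12\norm E_r$, which proves the theorem.
\end{proof}

\section{Open sets of systems having non-computable physical measures}\label{stat}

Let $\alpha\in[0,1]$ be limit computable. By repeating the terms of an approximating sequence, we find rationals $\alpha_k\in[0,1]$ which tend to $\alpha$ and are computable from $k$ in time $(\log k)^{O(1)}$. Asymptotic notation now refers to $k\to\infty$.

\subsection{An orbit descending through all levels}
Put $n_k=\lceil\log_2(k+2)\rceil$. Let $s_k(y)$ be the state at $v_0$, of color $0$ and content $y$, with stacks $2,3$ empty and with $\mathtt{RUN}(p_k)\,\mathtt{LOAD}$ on stack $1$. The program $p_k$ consists of a fixed text and of $k$ in binary. It outputs the following list.
\begin{enumerate}
\item[(a)] First come $n_k$ commands $\mathtt{WAIT}(\lceil n_k/2\rceil)$. Flips are inserted so that the $i$-th of them is executed in the color $\lfloor i\alpha_k\rfloor-\lfloor(i-1)\alpha_k\rfloor$, and so that the final color is $0$.
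\item[(b)] Next come commands replacing the content $y$ by $2^{-l}y+\eta^3z_{v_0}+\eta^5x_{k+1}$, where $x_{k+1}$ is the position of $s_{k+1}(0)$.
\item[(c)] Last comes the string corresponding to the starting vertex of $P$.
\end{enumerate}
The vector added in (b) is small and dyadic, with $O(\log k)$ digits. So (b) is done by $l$ operations $y_i\mapsto(y_i+b)/2$ on each coordinate, with $b\in\{0,\pm1\}$. The programs $p_k$ exist by the recursion theorem.

Let $\pi_k$ be the path followed from $s_k(y)$ until (a) and (b) have been executed. It ends at $\iota_{v_0}(s_{k+1}(\tilde y))$, where $|\tilde y|\leq|y|/2$ if $l=O(\log k)$ is large enough. Its length is $t_k=O(\sqrt k\log k)$, and only $(\log k)^{O(1)}$ of its steps lie outside the waits. For small $y$, it stays at a distance independent of $k$ from the boundaries of the boxes.

\begin{lemma}\label{descend}
There is a neighborhood $W_0$ of the state $(s_0(0),0)$ such that, whenever $\norm E_r$ is small enough, every orbit of $U_E$ starting in $W_0$ follows the infinite path
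\[
\pi_0\,\theta(\pi_1)\,\theta^2(\pi_2)\cdots .
\]
\end{lemma}

\begin{proof}
Let $E_k=\cR^kE$. Suppose that $U_{E_k}$ is at $(s_k(y),\omega)$, with $|y|,|\omega|\leq\sigma_k$. During the next $t_k$ steps it deviates from the unperturbed machine by at most $C^{t_k}\norm{E_k}_r$. If this quantity and $\sigma_k$ are small, it follows $\pi_k$. It then ends at the image under $I^{E_k}_{v_0}$ of a state $(s_{k+1}(\tilde y),\tilde\omega)$ of $U_{E_{k+1}}$. Enlarging $C$, we may take
\[
\sigma_{k+1}=\tfrac12\sigma_k+C^{t_k}\norm{E_k}_r .
\]
Since $t_k=o(k)$, Theorem \ref{attract} gives $\sup_kC^{t_k}\norm{E_k}_r=O(\norm E_r)$. So the induction continues forever if $\sigma_0$ and $E$ are small. The path $\pi_k$ of $U_{E_k}$ corresponds to the path $\theta^k(\pi_k)$ of $U_E$.
\end{proof}

\subsection{Convergence of the time averages}

\begin{proposition}\label{average}
For small $E$, there are probability measures $\nu_0,\nu_1$, carried by the states of colors $0$ and $1$ respectively, such that the empirical measures of every orbit of $U_E$ starting in $W_0$ converge to $(1-\alpha)\nu_0+\alpha\nu_1$.
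\end{proposition}

\begin{proof}
If $e$ is not a flip, then $\theta(e)$ has the color of $e$. Because of the idle list, the edges it uses are exactly those of $\cE$. So the matrix of $\theta$ on $\cE$ is positive. Let $N$ be its Perron--Frobenius eigenvalue. Then $|\theta^k(e)|\asymp N^k$ for these edges.

The number of flips in the image of a flip depends only on $P$, while $N\to\infty$ with $m$. Taking $m$ large, we have $|\theta^k(e)|=O(N^k)$ for the flips too.

Let $\psi$ be a continuous function of the state, and fix $j$. A step of $U_{E_j}$ along an edge $e$ gives a piece of orbit of $U_E$ along $\theta^j(e)$. Each point of this piece is obtained from the initial state by $j$ successive maps between boxes, each with derivative at most $\frac12$ by \eqref{contract}. So the average of $\psi$ on the piece is determined by $e$, up to an error which tends to $0$ as $j\to\infty$.

Now let $e$ be an edge of color $c$ other than a flip. As $k\to\infty$, the frequencies of the edges in $\theta^{k-j}(e)$ converge to a limit independent of $e$, by the Perron--Frobenius theorem. Since $j$ is arbitrary, the averages of $\psi$ on the pieces $\theta^k(e)$ converge uniformly to a number $\nu_c(\psi)$. This defines $\nu_c$.

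The waits of $\pi_k$ follow the same path up to color. So they all have the same duration $b_k\asymp\sqrt k\,N^k$ in $U_E$. Among the first $i$ of them, $i\alpha_k+O(1)$ have color $1$. Stop the orbit at any time during $\theta^k(\pi_k)$. The time spent outside completed waits is $O(b_k)$, and so is the total effect of the terms $O(1)$ over all stages. The elapsed time is at least $n_{k-1}b_{k-1}$, which is much larger than $b_k$. As $\alpha_k\to\alpha$, the averages of $\psi$ converge to $(1-\alpha)\nu_0(\psi)+\alpha\nu_1(\psi)$.
\end{proof}

\subsection{From machines to diffeomorphisms and polynomials}

\begin{proof}[Proof of Theorem A]
Let $n=\dim M$ and $q=n-10$. Place disjoint translates of $[-13,13]^{10}\times[-1,1]^q$ in $\R^n$, one for each vertex of $U$. Let $K_c$ be the union of those of color $c$. For each edge $e:v\to v'$, send the box $D_e\times[-1,1]^q$ at $v$ into the translate at $v'$ by
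\[
(x,\omega)\mapsto(g_e(x),\ c_e+bO_e\omega).
\]
Here the $c_e$ are distinct small vectors, $b>0$ is much smaller than their mutual distances, and $O_e$ is an orthogonal matrix chosen so that the map preserves orientation. This is an orientation preserving embedding of finitely many disjoint boxes. By the disc theorem \cite[Chapter 8]{Hirsch}, it extends to a compactly supported diffeomorphism $f_0$ of $\R^n$.

On the boxes, every map $f$ which is $C^r$-close to $f_0$ is a machine $U_E$ with $E$ small. Proposition \ref{average} gives a measure $\mu_f$ whose basin contains $W_0$ and which gives masses $1-\alpha$ and $\alpha$ to $K_0$ and $K_1$. It is invariant because $f$ is continuous.

Finally, $M$ contains an embedded closed ball of volume greater than $1-\varepsilon$. Choose an embedding of $\R^n$ in $M$ which sends a closed ball contained in $W_0$ onto it, and let $W$ be its interior. Transport $f_0$ by this embedding and extend it by the identity. A small $C^r$ neighborhood of this diffeomorphism is the required set $\mathcal U$.
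\end{proof}

\begin{proof}[Proof of Theorem B]
Take $\alpha=\sum4^{-i}$, the sum being over the indices $i\geq1$ of the Turing machines which halt. This number is limit computable, and it computes the halting problem. By Lemma \ref{mass}, so does every $\mu_f$.

For polynomials, use an embedding of $\R^n$ in the open unit ball. Compose the resulting diffeomorphism with a smooth map which is the identity near $K_0\cup K_1$ and sends the closed ball into its interior. This does not change the dynamics on the boxes. Approximate the composition in $C^r$ on the closed ball by a polynomial map. All polynomial maps with nearby coefficients then have the required measure.

By a theorem of Sacks \cite{Sacks}, the oracles which compute a given non-computable set form a null set. So almost every vector of coefficients fails to compute the halting problem, and hence fails to compute $\mu_f$.
\end{proof}

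\begin{remark}\label{converse}
The hypothesis on $\alpha$ cannot be weakened. Suppose that the time averages of a computable observable converge to $\alpha$ for an open set of polynomial maps and an open set of points. Choose a map with rational coefficients and a rational point. Its finite time averages form a computable sequence, so $\alpha$ is limit computable. The same argument applies to diffeomorphisms of any manifold on which the computable ones are dense, such as a torus or a sphere.
\end{remark}

\end{document}
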